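\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Partially hyperbolic flows on four-dimensional open books}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{partial hyperbolicity, center-stable submanifolds, open books}
\subjclass{37D30, 37C70}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Es}{E^s}
\newcommand{\Ec}{E^c}
\newcommand{\Eu}{E^u}
\newcommand{\Ecs}{E^{cs}}
\newcommand{\Ecu}{E^{cu}}
\newcommand{\del}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\qandq}{\quad\text{and}\quad}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}

\begin{document}

\begin{abstract}
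We show that the product of any closed orientable 3-manifold with a circle supports a partially hyperbolic flow. In particular, $S^3\times S^1$ has a strongly partially hyperbolic diffeomorphism, and $\bbT^4$ has one isotopic to the identity. We also show that every finitely presented group is a free factor of the fundamental group of a closed 4-manifold supporting such a flow.
\end{abstract}

\maketitle

\section{Introduction}

The classification of partially hyperbolic systems in dimension three rests on a topological obstruction found by Brin, Burago, and Ivanov \cite{BBI,BI}. If the fundamental group of the manifold is abelian, then the diffeomorphism must have an expanding eigenvalue on first homology. This excludes $S^3$ and $S^2\times S^1$, as well as the isotopy class of the identity on $\bbT^3$. Extensions of the obstruction, and the classification results which grew out of it, are described in \cite{Par,HP1}.

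In dimension six the situation is different, since Gogolev, Ontaneda, and Rodriguez Hertz found simply connected examples \cite{GORH}. It is natural to ask where the rigidity ends. A closed 4-manifold with a line field has zero Euler characteristic and hence infinite fundamental group. The simplest test case in dimension four is therefore $S^3\times S^1$.

This paper shows that the rigidity ends immediately. Any closed orientable 3-manifold supports partial hyperbolicity after it is multiplied by a single circle, and the fundamental group of a 4-dimensional example may contain any finitely presented group. The construction uses compact center-stable submanifolds, whose general properties were studied in \cite{Ham1}. It exploits a configuration which cannot occur in dimension three: a compact center-stable hypersurface crossing a compact center-unstable one.

\section{Statement of results}

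Let $M$ be a closed Riemannian manifold. We call a diffeomorphism $f:M\to M$ \emph{partially hyperbolic} if $TM$ is the sum of three non-zero continuous invariant subbundles $\Es$, $\Ec$, and $\Eu$ whose unit vectors at any one point satisfy
\[
\|Df v^s\|<\min\{1,\|Df v^c\|\}
\qandq
\max\{1,\|Df v^c\|\}<\|Df v^u\|.
\]
This is the strong, pointwise form of the definition. Write $\Ecs=\Ec\oplus\Es$ and $\Ecu=\Ec\oplus\Eu$. A flow is \emph{partially hyperbolic} if its time-$T$ map is partially hyperbolic for some $T>0$. All flows below are $C^\infty$.

\begin{thm}\label{thm:bundle}
Let $N$ be a closed connected orientable 3-manifold. Then $N\times S^1$, and more generally every principal circle bundle over $N$, supports a partially hyperbolic flow.
\end{thm}

\begin{cor}
Each of $S^3\times S^1$, $S^2\times\bbT^2$, and $\bbT^4$ has a partially hyperbolic diffeomorphism isotopic to the identity.
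\end{cor}

The method also reaches groups far from those of 3-manifolds. Let $F_n$ denote the free group of rank $n$.

\begin{thm}\label{thm:group}
Suppose a group $G$ has a finite presentation with $r$ relators. Then there is a closed orientable 4-manifold with fundamental group $G*F_{r+1}$ which supports a partially hyperbolic flow.
\end{thm}

For instance, the fundamental group may have an unsolvable word problem. The free factor cannot be omitted in general, since a closed orientable 4-manifold with zero Euler characteristic has positive first Betti number.

In dimension three, the compact surfaces tangent to $\Ecs$ or $\Ecu$ form a finite collection of pairwise disjoint tori \cite{Ham1,HP2}. Our examples behave differently.

\begin{thm}\label{thm:cross}
The flows in theorems \ref{thm:bundle} and \ref{thm:group} may be chosen with $\dim\Ec=2$ and with two compact invariant hypersurfaces, tangent to $\Ecs$ and $\Ecu$ respectively, which cross along a non-empty union of tori.
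\end{thm}

The first hypersurface is repelling, so the examples are not transitive. Also, all of our manifolds are open books, and we do not settle the existence problem for general 4-manifolds.

\begin{question}
Does every closed parallelizable 4-manifold support a partially hyperbolic diffeomorphism? Is there a transitive one on $S^3\times S^1$?
\end{question}

The idea of the proof is to take a 3-dimensional flow which has a strong unstable direction, and to run it forwards on two pages of an open book and backwards on two other pages. The missing strong direction on each page is supplied by the normal direction. Section \ref{sec:extend} gives a criterion for extending splittings, and section \ref{sec:book} uses it to construct the 4-dimensional flow. Sections \ref{sec:plug} and \ref{sec:chain} produce the flows on the pages. Section \ref{sec:cover} places such pages inside an arbitrary 3-manifold, and section \ref{sec:proofs} proves the theorems.

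\medskip

Several ingredients come from earlier work. Exchanging a normal direction with a tangential one by means of a shear is the ``bundle switching'' of \cite{RHRHU,Ham2,Ham3}. The closest result is in \cite{Ham3}, which builds examples on $N\times S^1$ under the assumption that $N$ already has a partially hyperbolic diffeomorphism. Other surgeries, performed along Anosov submanifolds of a given system, appear in \cite{Gog}. Our pages are modelled on the derived-from-Anosov flows of Franks and Williams \cite{FW}, and the word ``plug'' is borrowed from \cite{BBY}. Spreading a Dehn twist over a long collar is an idea of \cite{BPP}. For open books on 4-manifolds which fiber over 3-manifolds, see also \cite{CPV}.

\section{Extending splittings}\label{sec:extend}

Let $\phi_t$ be a flow. Call a compact invariant set $\Lam$ \emph{$u$-split} if the tangent bundle over $\Lam$ has a continuous invariant splitting $\Ecs\oplus\Eu$ with $\dim\Eu=1$, and there is $T>0$ such that
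\[
\|D\phi_T v^u\|>2\max\{1,\|D\phi_T v^{cs}\|\}
\]
for all unit vectors $v^u\in\Eu$ and $v^{cs}\in\Ecs$ based at the same point. We use the following standard consequences of invariant cone families; see \cite[Appendix B]{BDV} for background.

\begin{enumerate}
\item[(C1)] If the forward orbit of $x$ tends to a $u$-split set, there is a unique hyperplane $E(x)$ such that the forward iterates of lines in $E(x)$ tend to $\Ecs$ and those of all other lines tend to $\Eu$.

\item[(C2)] If the backward orbit of $x$ tends to a $u$-split set, there is a unique line $F(x)$ whose backward iterates tend to $\Eu$. Those of all other lines tend to $\Ecs$. If lines $l_t$ at $\phi_{-t}(x)$ stay away from $\Ecs$ as $t\to\infty$, then $D\phi_t(l_t)\to F(x)$.

\item[(C3)] Suppose a vector field on a compact manifold points inward along the boundary and its maximal invariant set is $u$-split. Then the same holds for all $C^1$-nearby vector fields, and $E(x)$ depends continuously on $x$ and on the vector field.

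\item[(C4)] Suppose a compact invariant set has a continuous invariant hyperplane field $\Ecs$, and the above inequality holds with the quotient line bundle in place of $\Eu$. Then the set is $u$-split.
\end{enumerate}
A nowhere zero vector field is not expanded by its own flow on a compact set. It therefore lies in $E(x)$ and does not span $F(x)$.

The next lemma is a version for flows of a criterion in \cite{Ham2}. We prove it using the projective flow, in the manner of Selgrade \cite{Sel}.

\begin{lemma}\label{lemma:extend}
Let $Y$ be a compact invariant set containing disjoint $u$-split sets $\Lam_1,\dots,\Lam_m$. Suppose that for every other point $x\in Y$,
\begin{enumerate}
\item there are $j>i$ such that the orbit of $x$ tends to $\Lam_j$ in the past and to $\Lam_i$ in the future, and
\item $F(x)$ is not contained in $E(x)$.
\end{enumerate}
Then $Y$ is $u$-split, with $\Ecs(x)=E(x)$ and $\Eu(x)=F(x)$.
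\end{lemma}

\begin{proof}
Consider the induced flow on the compact space of tangent lines based in $Y$. Let $R_i$ and $A_i$ be the sets of lines in $\Ecs$ and $\Eu$ over $\Lam_i$. Order them as
\[
R_m>\dots>R_1>A_m>\dots>A_1.
\]
Item (2) says that no orbit runs from an $A_j$ to an $R_i$. Hence every orbit outside these sets runs from a higher one to a lower one, and they form a Morse decomposition. By \cite[Chapter II]{Con}, the lines which tend to $\bigcup A_i$ in the past form a compact attractor, and its dual repeller consists of the lines which tend to $\bigcup R_i$ in the future.

The attractor is the set of lines $F(x)$ and the repeller is the set of lines inside the hyperplanes $E(x)$. As both are closed, $E\oplus F$ is a continuous splitting. The lines spanned by $v+w$, for unit vectors $v\in E(x)$ and $w\in F(x)$, form a compact set disjoint from the repeller. They converge uniformly to the attractor, so $\|D\phi_t v\|/\|D\phi_t w\|$ tends uniformly to zero. Finally, every invariant measure on $Y$ is supported on $\bigcup\Lam_i$ and so has a positive exponent along $F$. This implies that $F$ is uniformly expanded.
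\end{proof}

\section{Binding a book}\label{sec:book}

Let $K$ be a compact connected orientable 3-manifold with non-empty boundary, and let $\psi$ be a diffeomorphism of $K$ supported in the interior. The mapping torus of $\psi$ has boundary $\del K\times S^1$. Attaching $\del K\times D^2$ gives a closed orientable 4-manifold, the \emph{open book} $M(K,\psi)$. The surface $\del K\times 0$ is its \emph{binding}.

Let $K_\infty$ be $K$ with a collar $\del K\times(-\infty,0]$ attached, and write $\rho$ for the collar coordinate. Call vector fields $V_+$ and $V_-$ on $K_\infty$ a \emph{transverse pair} if the following hold.
\begin{enumerate}
\item On the collar, $V_\pm=\del_\rho\pm Z$ for a vector field $Z$ on $\del K$.
\item The maximal invariant set $\Lam_\pm$ of $V_\pm$ in $K$ is $u$-split.
\item If $\xi_\pm$ is the plane field on $K_\infty$ given by (C1) for $V_\pm$, then $V_-\notin\xi_+$ and $V_+\notin\xi_-$ at every point.
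\end{enumerate}
By (3), neither field has a zero, and so $V_\pm\in\xi_\pm$.

\begin{prop}\label{prop:book}
If $(V_+,V_-)$ and $(V_+,\psi_*V_-)$ are both transverse pairs, then $M(K,\psi)$ supports a partially hyperbolic flow with $\dim\Ec=2$. It has compact invariant hypersurfaces tangent to $\Ecs$ and $\Ecu$ which cross along the binding.
\end{prop}

We first construct the flow. Choose $\kappa>1$ so that $e^\kappa$ is more than twice the norm of the derivative of the time-one map of $-V_\pm$ at points of $\Lam_\pm$, and of $\pm Z$ on $\del K$. Choose a smooth function $\sigma:K_\infty\to(0,\infty)$ which is constant on $K$, is a non-decreasing function of $\rho$ on the collar, and equals $e^{\kappa\rho}$ for $\rho\le-1$.

Take four copies $B_0,B_1,B_2,B_3$ of the block
\[
\{(x,s)\in K_\infty\times\bbR:\ |s|\le\sigma(x)\}.
\]
In each block, call $\{s=0\}$ the \emph{page} and $\{s=\pm\sigma\}$ the \emph{faces}. Define
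\[
\Phi=
\begin{cases}
\phantom{-}V_+-\kappa s\,\del_s &\text{on $B_0$ and $B_2$,}\\
-V_-+\kappa s\,\del_s &\text{on $B_1$ and $B_3$.}
\end{cases}
\]
The derivative of $\log(|s|/\sigma)$ along $\Phi$ is at most $-\kappa$ on the even blocks and at least $\kappa$ on the odd blocks. Thus $\Phi$ is transverse to all faces, entering the even blocks and leaving the odd ones.

Identify each face with $K_\infty$ by projection. Glue the face $s=\sigma$ of $B_k$ to the face $s=-\sigma$ of $B_{k+1}$, with indices mod 4, using the identity for $k=0,1,2$ and $\psi$ for $k=3$. Taking flow lines as collars of the faces makes the union a smooth manifold on which $\Phi$ is smooth.

For $x=(z,\rho)$ with $\rho\le-1$, define coordinates $a,b$ on $B_k$ by
\[
a+ib=i^k(e^{\kappa\rho}+is).
\]
These agree on the glued faces, and they identify this part of the manifold with the product of $\del K$ and a square with its center removed. In all four blocks,
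\begin{equation}\label{eq:saddle}
\Phi=Z+\kappa a\,\del_a-\kappa b\,\del_b.
\end{equation}
As this field is smooth and transverse to the faces, $(z,a,b)$ are smooth coordinates. Add the missing set $\del K\times 0$. The result is $M(K,\psi)$, since the part over $\{\rho\le-1\}$ is now $\del K$ times a disk and the rest is the mapping torus. Equation \eqref{eq:saddle} extends $\Phi$ smoothly over the binding.

\begin{lemma}\label{lemma:usplit}
The whole manifold $M(K,\psi)$ is $u$-split for $\Phi$, and the odd pages are tangent to $\Ecs$.
\end{lemma}

\begin{proof}
Let $\Lam_1$ be the two copies of $\Lam_+\times0$ in the even pages, let $\Lam_2$ be the binding, and let $\Lam_3$ be the two copies of $\Lam_-\times0$ in the odd pages. By the choice of $\kappa$, these are $u$-split, with the following bundles.
\[
\begin{array}{c|c|c}
&\Ecs&\Eu\\ \hline
\Lam_1&\xi_+\oplus\bbR\del_s&\text{the unstable line of }V_+\\
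\Lam_2&T\del K\oplus\bbR\del_b&\bbR\del_a\\
\Lam_3&TK\oplus 0&\bbR\del_s
\end{array}
\]
The even blocks are forward invariant, and $E=\xi_+\oplus\bbR\del_s$ throughout them. The odd blocks are backward invariant, and $F=\bbR\del_s$ throughout them. To apply lemma \ref{lemma:extend}, we check the three remaining types of orbit.

An orbit in an odd page runs from $\Lam_3$ to $\Lam_2$. Near the binding it lies in $\{a=0\}$, where $F=\bbR\del_a$. By \eqref{eq:saddle}, $E=\ker da$ is the tangent space of the page. It does not contain $F$.

An orbit in an even page runs from $\Lam_2$ to $\Lam_1$. Near the binding, \eqref{eq:saddle} gives $F=\bbR\del_a=\bbR\del_\rho$. Since $2\del_\rho=V_++V_-$ with $V_+\in\xi_+$ and $V_-\notin\xi_+$, this line is not in $E$.

Any other orbit runs from $\Lam_3$ to $\Lam_1$ and crosses a face $\Sigma$ once. At the crossing point, a subspace of the form $P\oplus\bbR\del_s$, written in either block, meets $T\Sigma$ in the copy of $P$. On the odd side, $F$ and $\Phi$ span the plane $\bbR V_-\oplus\bbR\del_s$, which meets $T\Sigma$ in $\bbR V_-$. On the even side, $E$ contains $\Phi$ and meets $T\Sigma$ in $\xi_+$. If $F$ were contained in $E$, then $\xi_+$ would contain $V_-$ or $\psi_*V_-$, depending on the face. Both are excluded by hypothesis.
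\end{proof}

\begin{proof}[Proof of proposition \ref{prop:book}]
Replacing $\Phi$ by $-\Phi$ exchanges the even and odd blocks, exchanges $V_+$ and $V_-$, and replaces $\psi$ by $\psi^{-1}$. The hypotheses are symmetric under this change. Hence lemma \ref{lemma:usplit} gives two splittings, $\Ecs\oplus\Eu$ and $\Ecu\oplus\Es$.

Vectors outside $\Ecs$ grow in forward time, so $\Es\subset\Ecs$. Similarly, $\Eu\subset\Ecu$. With $\Ec=\Ecs\cap\Ecu$, the splitting $\Es\oplus\Ec\oplus\Eu$ is partially hyperbolic for the time-$T$ map when $T$ is large. The two odd pages and the binding form a compact hypersurface tangent to $\Ecs$, given by $a=0$ near the binding. The even pages likewise give one tangent to $\Ecu$, with equation $b=0$.
\end{proof}

\section{Pages from plugs}\label{sec:plug}

A \emph{plug} is a compact orientable 3-manifold $Q$, possibly disconnected, with a nowhere zero vector field $V$ which points inward along the boundary and whose maximal invariant set is $u$-split. We also require a choice of coorientation of the plane field $\xi$ given by (C1).

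A \emph{marking} of a plug consists of a free circle action on each boundary component, and a vector field $Z$ on $\del Q$ which is invariant under the action and positively transverse to $\xi$. In particular, the boundary components are tori. Write $\del_\tau$ for the generator of the action and call its orbits \emph{$\tau$-circles}. A \emph{twist} at a boundary torus $T$ is a diffeomorphism supported in a collar $T\times[0,1]$ which acts on $T\times\{t\}$ through the circle action, making one full turn as $t$ goes from $0$ to $1$.

\begin{thm}\label{thm:plug}
Let $Q$ be a marked plug. Suppose $K$ is connected and orientable, has non-empty boundary, and is obtained from $Q$ by gluing some boundary tori in pairs by diffeomorphisms which take $Z$ to $-Z$. Let $\psi$ be any product of powers of the twists at the boundary tori of $Q$. Then the conclusions of proposition \ref{prop:book} hold for $M(K,\psi)$.
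\end{thm}

\begin{proof}
We define $V_\pm$ on $Q$, then on collars, and then on necks joining the collars.

Use the flow of $V$ to define a coordinate $\rho\ge0$ near $\del Q$, so that $V=\del_\rho$. By a partition of unity, there is a smooth vector field $X$ on $Q$, positively transverse to $\xi$, which equals $Z$ in these coordinates near the boundary. Put
\[
V_\pm=V\pm\ep X.
\]
By (C3), we may fix $0<\ep<1$ so that both fields are nowhere zero, have $u$-split maximal invariant sets, and have plane fields $\xi_\pm$ transverse to $X$. As $V_\mp=V_\pm\mp2\ep X$, it follows that $V_\mp\notin\xi_\pm$ on $Q$.

Attach a collar $T\times[-R,0]$ to each boundary torus $T$, where $R$ will be chosen at the end. On the collars, set $V=\del_\rho$ and $X=Z$. If $T$ is not glued, continue the collar to $\rho=-\infty$ in the same way.

If $T$ is glued to $T'$, join their collars by a neck $T\times[-\eta,\eta]$ with coordinate $h$. The end $h=\eta$ is attached to the collar of $T$, and the end $h=-\eta$ is attached to the collar of $T'$ by the gluing map. Fix a smooth function $\vartheta_0:[-1,1]\to[0,\pi]$ which equals $\pi$ near $-1$, equals $0$ near $1$, and has negative derivative wherever $0<\vartheta_0<\pi$. With $\vartheta=\vartheta_0(h/\eta)$, define
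\[
V=\cos\vartheta\,\del_h+\sin\vartheta\,Z
\qandq
X=-\sin\vartheta\,\del_h+\cos\vartheta\,Z.
\]
Since the gluing takes $Z$ to $-Z$, these match the fields on both collars. This defines $V_\pm=V\pm\ep X$ on a copy of $K_\infty$.

On the collars and necks, let $P$ be the plane field spanned by $Z$ and the direction of the interval. It is integrable and $V_+,V_-$ is a basis for it, so it is invariant under both flows.

We study $V_+$, the argument for $V_-$ being the same. On a neck, its $\del_h$ component is $\cos\vartheta-\ep\sin\vartheta$. This vanishes on exactly one torus $T_+$, where its $h$-derivative is a positive constant divided by $\eta$. The flow along $T_+$ does not depend on $\eta$. For small $\eta$, (C4) shows that $T_+$ is $u$-split with $\Ecs$ equal to its tangent bundle.

Every other point $x$ of a collar or neck flows into $Q$. On $\del Q$ we have $Z\notin\xi_+$, and so the invariance of $P$ gives
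\begin{equation}\label{eq:plane}
E(x)\cap P(x)=\bbR V_+(x).
\end{equation}
If the backward orbit of $x$ tends to $T_+$, then (C2), applied to the lines $\bbR\del_h$, shows that $F(x)\subset P(x)$. As $F(x)\ne\bbR V_+(x)$, it is not contained in $E(x)$. Lemma \ref{lemma:extend} now shows that the maximal invariant set of $V_+$ in $K$ is $u$-split. Equation \eqref{eq:plane} also holds on $T_+$, and it implies that $V_-\notin\xi_+$ on all collars and necks. Hence $(V_+,V_-)$ is a transverse pair.

Finally, represent $\psi$ on each collar $T\times[-R,0]$ by a rotation whose angle is a fixed function of $\rho/R$. As the circle action preserves $Z$,
\[
(\psi^{\pm1})_*V_\mp=V_\pm\mp2\ep Z+O(1/R)\,\del_\tau
\]
on these collars. There is $c>0$ such that $Z+t\del_\tau\notin\xi_\pm$ on $\del Q$ whenever $|t|<c$. Both $Z$ and $\del_\tau$ are invariant under the flows of $V_\pm$ on the collars, so the same $c$ works on the entire collars, whatever the value of $R$. For large $R$, therefore, $\psi_*V_-\notin\xi_+$ and $\psi^{-1}_*V_+\notin\xi_-$. This says that $(V_+,\psi_*V_-)$ is a transverse pair, and proposition \ref{prop:book} applies.
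\end{proof}

A twist is isotopic to the identity if one end of its collar is allowed to rotate. This gives a second description of the manifold, in which $\theta$ and $\tau$ denote the classes of the $S^1$ factor and of a $\tau$-circle.

\begin{lemma}\label{lemma:describe}
With a suitable sign convention for twists, the manifold $M(K,\psi)$ in theorem \ref{thm:plug} is obtained from $Q\times S^1$ as follows. At a glued torus with a total of $n$ twists, the two copies of $T\times S^1$ are glued by a map which extends the gluing of $T$ and takes $\theta$ to $\theta+n\tau$. At an unglued torus with $n$ twists, a copy of $\bbT^2\times D^2$ is attached so that $\theta+n\tau$ bounds a disk. \qed
\end{lemma}

\section{Chain links}\label{sec:chain}

For $j\ge1$, the matrix
\[
A_j=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\j&1\end{pmatrix}
\]
defines an Anosov automorphism of the torus $\bbR^2/(\bbZ\times j\bbZ)$ with positive eigenvalues. It fixes each of the $j$ points coming from $\bbZ^2$. Let $Y_j$ be the mapping torus with the corresponding $j$ closed orbits removed, equipped with the suspension flow.

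\begin{lemma}\label{lemma:da}
Let $Y$ be a finite cover of $Y_j$. Remove from $Y$ small neighbourhoods of its ends and of finitely many closed orbits. The resulting manifold is a marked plug.
\end{lemma}

\begin{proof}
Let $\lam=e^\ell>1$ be the unstable eigenvalue. Use local coordinates $(x,y,t)$, where $x$ and $y$ are the unstable and stable linear coordinates and the flow is $\del_t$. The forms $\lam^tdx$, $\lam^{-t}dy$, and $dt$ are globally defined. Near a closed orbit $x=y=0$ of period $n$, the functions $p=\lam^tx$, $q=\lam^{-t}y$, and $t\in\bbR/n\bbZ$ are coordinates. Replace $\del_t$ by
\[
V=\del_t+\tfrac32\ell\,\beta(p^2+q^2)\,y\,\del_y,
\]
where $\beta:[0,\infty)\to[0,1]$ is non-increasing, equals $1$ near zero, and has small support. Do this near each chosen closed orbit. For the ends of $Y$, do it near the orbits removed to form $Y_j$ and then lift. Close to such an orbit, $\dot p=\ell p$ and $\dot q=\ell q/2$. After removing thin tubes $p^2+q^2<r^2$, the field $V$ points inward.

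The flow of $V$ multiplies $\lam^tdx$ by $e^{\ell t}$. The kernel $\xi$ of this form is spanned by $V$ and $\del_y$. The direction of $\del_y$ is invariant and, as measured by $\lam^{-t}dy$, grows at the rate
\[
-\ell+\tfrac32\ell(\beta+2q^2\beta')\le\tfrac12\ell.
\]
By (C4), we have a plug whose plane field is $\xi$, cooriented by $\lam^tdx$.

On the boundary of a tube, write $p+iq=re^{i\varphi}$ and $\tau=2\pi t/n$. Then
\[
\lam^tdx=dp-\ell p\,dt=-r(\sin\varphi\,d\varphi+c\cos\varphi\,d\tau)
\]
with $c>0$. For $k\in\bbZ$ and $\delta>0$, define
\begin{equation}\label{eq:Z}
Z_k=-\delta\sin\varphi\,(\del_\varphi+k\del_\tau)-\cos\varphi\,\del_\tau.
\end{equation}
The form takes the value $r(\delta\sin^2\varphi+ck\delta\sin\varphi\cos\varphi+c\cos^2\varphi)$ on $Z_k$, which is positive when $ck^2\delta<4$. Thus $Z_k$ and rotation in $\tau$ give a marking. At the ends of $Y$, lift this marking and rescale the generator so that the lifted action is a free circle action.
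\end{proof}

\begin{lemma}\label{lemma:chain}
The manifold $Y_j$ is the complement of a link $C_j\subset S^3$ whose meridians are the $\tau$-circles. The link $C_1$ is the figure-eight knot, and $C_4$ is a closed chain of four unknots.
\end{lemma}

\begin{proof}
Use the standard coordinates $(x_1,x_2)$ on $\bbR^2$. Consider maps
\[
(x_1,x_2)\mapsto(x_1+g(x_2),x_2)
\]
where $g$ is non-decreasing, is linear near zero, and satisfies $g(x_2+1)=g(x_2)+1$. Through such maps, the first factor of $A_j$ is isotopic to the product of Dehn twists along the $j$ circles $x_2\in\frac12+\bbZ$. In the same way, the second factor is isotopic to one Dehn twist, of the opposite sign, along $x_1=\frac12$.

The punctured torus is a regular neighbourhood of these $j+1$ circles. The product of the twists is therefore the monodromy of the fibered link $C_j$ obtained by plumbing $j$ Hopf bands of one sign onto a Hopf band of the other sign \cite{Sta}. This is the usual fibration of the figure-eight knot for $j=1$ and of a chain link with $j$ components for larger $j$; see, for instance, \cite{Lei}.

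During the isotopy, the derivative at each puncture moves from $A_j$ to the identity through matrices with non-negative entries. These all map the first quadrant into itself, and that quadrant contains an unstable eigenvector. Hence the circle which follows this eigenvector once around the removed orbit is homotopic, in the boundary torus, to the meridian of $C_j$. It is a $\tau$-circle.
\end{proof}

Label the components of $C_4$ cyclically as $J_1,J_2,J_3,J_4$. Consecutive components have linking number $\pm1$, and $J_1\cup J_3$ is a trivial link. The exterior $W$ of $J_1$ is thus a solid torus with the following properties:
\begin{enumerate}
\item[(W1)] each of $J_2$ and $J_4$ generates $H_1(W)$;
\item[(W2)] $J_3$ is an unknot inside a ball in $W$; and
\item[(W3)] a meridian of $W$ meets each $\tau$-circle of $\del W$ once.
\end{enumerate}

\section{Branched covers}\label{sec:cover}

In this section, $N$ is a closed connected oriented 3-manifold. Hilden, Lozano, and Montesinos proved that every such manifold has a finite branched covering map to $S^3$ whose branch set is the figure-eight knot \cite{HLM}. Fix one, and let $L\subset N$ be the full preimage of the knot. Then $N\setminus L$ is a finite cover of $Y_1$ and carries the lifted suspension flow. By lemmas \ref{lemma:da} and \ref{lemma:chain}, the exterior of $L$ is a marked plug whose $\tau$-circles are the meridians of $L$.

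\begin{lemma}\label{lemma:even}
For any orientation of $L$, its homology class lies in $2H_1(N)$.
\end{lemma}

\begin{proof}
Extend $Z$ to a field $X$ transverse to $\xi$. Then $V$, $X$, and the orientation give a framing of the exterior of $L$. By \eqref{eq:Z}, along a meridian lying over $\varphi=0$, the field $X$ is tangent to the meridian while $V$ is transverse to the boundary torus. The framing thus makes one full turn relative to a framing defined on the meridian disk, and represents the non-trivial element of $\pi_1SO(3)$. It follows that $[L]$ mod 2 is Poincar\'e dual to $w_2(N)$. This class is zero, as $N$ is parallelizable.
\end{proof}

The next proof uses a horseshoe in the flow on $Y_1$. The closed orbits of this flow were studied by Birman and Williams \cite{BW}.

\begin{lemma}\label{lemma:orbits}
Every free homotopy class of loops in $N$ contains infinitely many closed orbits of the flow on $N\setminus L$, each traversed once.
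\end{lemma}

\begin{proof}
Write $A=A_1$ and $v=(0,1)$. Let $D\subset\bbR^2$ be the open rectangle with diagonal $[0,v]$ and sides parallel to the eigendirections of $A$. As $A$ is symmetric, $D$ lies in the open disk with diameter $[0,v]$, and so it embeds in the punctured torus. Use it as a base ``point'' for $\Gamma=\pi_1(Y_1)$.

The lifts $u\mapsto Au$ and $u\mapsto Au-(1,0)$ fix the corners $0$ and $v$ respectively. Each stretches a strip of relative width $1/\lam<\frac12$ across $D$, and so they define a horseshoe. Let $m_0,m_1\in\Gamma$ be the classes of orbit segments of length one starting in the two strips. Taking segments close to the corners shows that both are meridians. Every positive word in $m_0$ and $m_1$ which uses both letters and is not a proper power is the class of a closed orbit through $D$, whose least period is the length of the word.

We claim that $m_0$ and $m_1$ generate $\Gamma$. Let $I$ be the diagonal $[0,v]$ with small neighbourhoods of its ends removed. The element $m_0^{-1}m_1$ is represented in the fiber by $A(I)$, which runs from $D$ to $D+(1,0)$. Join its ends to the centers of these rectangles by straight segments. The resulting path lies in the strip $0<x_2<1$, which contains no lattice point. So $m_0^{-1}m_1$ is the straight closed curve of direction $(1,0)$ through the center of $D$. Similarly, $m_0m_1^{-1}$ is represented by $A^{-1}(I)$, which runs from $D$ to $D+(-1,1)$ in the strip $0<x_1+x_2<1$. It is the straight closed curve of direction $(-1,1)$. These two curves meet exactly once, so they generate the fundamental group of the fiber. The claim follows.

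Let $H\subset\Gamma$ be the finite index subgroup defined by the cover $N\setminus L$. Choose $d\ge1$ so that all conjugates of $m_0^d$ and $m_1^d$ in $\Gamma$ lie in $H$. Each such conjugate is freely homotopic to a multiple of a meridian of $L$, and so it lies in the kernel of the surjection $H\to\pi_1(N)$.

Given an element of $\pi_1(N)$, write a preimage in $H$ as a word in $m_0^{\pm1}$ and $m_1^{\pm1}$. Replace each $m_i^{-1}$ by $m_i^{d-1}$ and append $m_1^dm_0^{dk}$. This gives a positive word in $H$ with the same image in $\pi_1(N)$. For large $k$, it has a unique longest cyclic run of the letter $m_0$ and is not a proper power. The corresponding closed orbits lift to the desired ones, and their periods increase with $k$.
\end{proof}

We now enlarge $L$ along closed orbits.

\begin{prop}\label{prop:insert}
Let $\gamma_0,\dots,\gamma_r$ be distinct closed orbits in $N\setminus L$. There are disjoint tubular neighbourhoods $W_i$ of the $\gamma_i$, each identified with $W$, with the following property. Let $\hat L$ be the union of $L$ and the copies of $J_2\cup J_3\cup J_4$ in the $W_i$. Then the exterior $K$ of $\hat L$ is obtained from a marked plug as in theorem \ref{thm:plug}, by gluing along the tori $\del W_i$. The $\tau$-circles on $\del K$ are meridians of $\hat L$, and those on $\del W_i$ are longitudes of $W_i$.
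\end{prop}

\begin{proof}
By lemma \ref{lemma:da}, the exterior $Q'$ of $L\cup\gamma_0\cup\dots\cup\gamma_r$ and the exterior $Q''$ of $C_4$ are plugs. The torus around $\gamma_i$ has coordinates $(\varphi,\tau)$ in which $\tau=0$ is a meridian. By (W3), a meridian of $W$ has the form $\tau=k\varphi$ in the coordinates on the torus around $J_1$. Glue a copy of $Q''$ to $Q'$ at each $\gamma_i$ by
\[
(\varphi,\tau)\mapsto(\varphi,\tau+k\varphi).
\]
This matches the meridians, so it replaces a tube around $\gamma_i$ by a copy of $W$ without changing $N$. It also takes $\tau$-circles to $\tau$-circles and $Z_0$ to $Z_k$. Take $\delta$ small in \eqref{eq:Z}. Mark $Q'$ using $Z_0$. Give $Q''$ the opposite coorientation and mark it using $-Z_k$.
\end{proof}

\section{Circle bundles and groups}\label{sec:proofs}

\begin{lemma}\label{lemma:bundle}
Let $\hat L$ be a non-empty oriented link in $N$ with exterior $K$. The principal circle bundle over $N$ with Euler class dual to $[\hat L]$ is obtained from $K\times S^1$ by attaching a copy of $\bbT^2\times D^2$ to each boundary component so that $\theta\pm\tau$ bounds a disk, where $\tau$ is the meridian.
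\end{lemma}

\begin{proof}
The associated complex line bundle has a section which vanishes transversely along $\hat L$ and nowhere else. It identifies the circle bundle over $K$ with $K\times S^1$. Near a component of $\hat L$, choose coordinates $(\varphi,w)\in S^1\times D^2$ and a trivialization in which the section is the complex number $w$. If $u$ is the fiber coordinate in this trivialization, then $e^{i\theta}=u\bar w/|w|$. The disks on which $\varphi$ and $u$ are constant are bounded by the curves on which $\varphi$ and $\theta+\arg w$ are constant.
\end{proof}

Recall that the result of attaching $\bbT^2\times D^2$ to a boundary 3-torus is determined, up to diffeomorphism, by the class which bounds the disk.

\begin{proof}[Proof of theorem \ref{thm:bundle}]
For $e\in H_1(N)$, let $M_e$ be the bundle with Euler class dual to $e$. Orient $L$, and write $[L]=2c$ by lemma \ref{lemma:even}. By lemma \ref{lemma:orbits}, there is a closed orbit $\gamma_0$ in the class $e-c$. Apply proposition \ref{prop:insert} to this single orbit. By (W1) and (W2), the new components may be oriented so that
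\[
[\hat L]=[L]+2[\gamma_0]=2e.
\]
Lemmas \ref{lemma:describe} and \ref{lemma:bundle} show that $M_{2e}=M(K,\psi)$, where $\psi$ consists of one twist, of the appropriate sign, at each component of $\del K$. By theorem \ref{thm:plug}, $M_{2e}$ supports a partially hyperbolic flow. The quotient of $M_e$ by the subgroup $\{\pm1\}\subset S^1$ is $M_{2e}$, and so the flow lifts to $M_e$.
\end{proof}

For $S^3\times S^1$, neither a branched cover nor a neck is needed. The page may be taken as the exterior of the figure-eight knot, with a single twist as monodromy.

\begin{proof}[Proof of theorem \ref{thm:group}]
Write $G=\langle g_1,\dots,g_k\mid w_1,\dots,w_r\rangle$, and let $N$ be the connected sum of $k$ copies of $S^2\times S^1$, so that $\pi_1(N)$ is free on the $g_i$. By lemma \ref{lemma:orbits}, choose distinct closed orbits $\gamma_0,\dots,\gamma_r$ such that $\gamma_i$ is freely homotopic to $w_i$ for $i\ge1$. Let $K$ be given by proposition \ref{prop:insert}. Define $\psi$ to have
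\begin{itemize}
\item one twist at each component of $L$, at each copy of $J_2$ and $J_4$, and at each of $\del W_1,\dots,\del W_r$; and
\item no twist at the copies of $J_3$ or at $\del W_0$.
\end{itemize}
Then $M=M(K,\psi)$ supports a partially hyperbolic flow by theorem \ref{thm:plug}.

We compute $\pi_1(M)$ from lemma \ref{lemma:describe} and van Kampen's theorem. The components of the plug are glued in the pattern of a tree. Each contributes its own fundamental group and a circle factor $\theta$. In each copy of $Q''$, the filling at $J_3$ kills $\theta$. The untwisted gluing along $\del W_0$ then kills $\theta$ in $Q'$. Once these generators are removed, the only relations added to those of $\pi_1(K)$ are $\tau=1$ at each twisted torus.

Killing the meridians of $L$ and of the copies of $J_2$ and $J_4$ gives the fundamental group of the complement in $N$ of the $r+1$ copies of $J_3$. By (W2), these are unknots in disjoint balls, so the group is $\pi_1(N)*F_{r+1}$. For $i\ge1$, the $\tau$-circle on $\del W_i$ is a longitude which misses these balls, and it represents a conjugate of $w_i\in\pi_1(N)$. Killing these elements leaves $G*F_{r+1}$.
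\end{proof}

\begin{proof}[Proof of theorem \ref{thm:cross}]
Each of the above flows is given by proposition \ref{prop:book}, with a binding made of tori, or is the lift of such a flow to a double cover.
\end{proof}

\end{document}
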